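\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}}

\title{On soliton resolution without symmetry\\ for generic nonlinear Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the real nonlinear Klein--Gordon equation in three dimensions, with no damping, no external potential, and no symmetry of the data. For a Baire generic nonlinearity which can focus only positive values of the field, we prove that all radiationless solutions are solitary waves. Consequently, every solution which stays bounded in the energy space splits, as $t\to\infty$, into finitely many solitary waves with fixed profiles and velocities and a remainder which tends to zero in $L^q$, $2<q<6$.
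\end{abstract}

\noindent\textbf{Key words.} Soliton resolution conjecture, nonlinear Klein--Gordon equation, radiationless solutions, generic nonlinearity

\noindent\textbf{AMS subject classifications.} 35B40, 35B41, 35L71, 37K40

\section{Introduction}

This article concerns the long-time behavior of large solutions to the Poincar\'e invariant equation
\begin{equation}\label{kg}
\Box u+u=f(u),\qquad \Box=\p_t^2-\Delta,\qquad u(x,t)\in\R,\quad x\in\R^3,
\end{equation}
where $f(0)=f'(0)=0$. A positive radial solution $Q\in H^1(\R^3)$ to $-\Delta Q+Q=f(Q)$ will be called a \emph{profile}. It generates the solitary waves
\[
Q^v(x-x_0-vt),\qquad Q^v(x)=Q\Big(\sqrt{|x|^2+\tfrac{(v\cdot x)^2}{1-|v|^2}}\Big),\qquad |v|<1 .
\]
By the \emph{norm} of a solution we mean $\sup_t\|(u,u_t)\|_{H^1\times L^2}$, and we write $e_0=\frac12(u_t^2+|\nabla u|^2+u^2)$.

\begin{definition}
A solution on $\R^3\times\R$ of finite norm is \emph{radiationless} with velocity $v$, $|v|\le1$, if
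\[
\lim_{t\to\pm\infty}\int_{|x-vt|>\eta|t|}e_0\,dx=0\qquad\forall\eta>0 .
\]
\end{definition}

The soliton resolution conjecture predicts that bounded solutions break up into solitary waves and dispersing radiation \cite{Soffer,Tao}. Komech \cite{Komech} stated it for generic equations with a given symmetry group. His program has two steps: to show that the omega-limit solutions have compact spectrum in time, and to show that solutions with compact spectrum are solitary waves. It was carried out for point nonlinearities in \cite{KK}. For translation invariant equations, Comech \cite{Comech} completed the second step for a class of algebraic nonlinearities and left the first one open.

Here we determine the omega-limit solutions to \eqref{kg} directly. We consider nonlinearities of at most cubic growth with $f(u)\ge u$ for $u\le0$. This class contains $u^2$, $|u|^3$, and the false vacuum models $u^2-\lambda u^3$, $\lambda>0$. For a generic $f$ in this class, we prove that every solution of finite norm on $[0,\infty)$ satisfies
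\[
\Big\|u(t)-\sum_{j=1}^nQ_j^{v_j}(\cdot-x_j(t))\Big\|_{L^q}\to0,\qquad t\to\infty,\quad 2<q<6,
\]
with $x_j(t)/t\to v_j$; see Theorem~\ref{main} below. The theorem also covers generic nonlinearities near $u^3$, for solutions which obey a pointwise lower bound.

The earlier results on the focusing equation \eqref{kg} known to us treat energies below or slightly above that of the ground state \cite{IMN,NS}, or construct multi-solitons \cite{CM}. With damping, resolution is known for radial solutions \cite{BRS} and in one dimension \cite{CMY}. For the Schr\"odinger equation in high dimensions, Tao \cite{Tao} obtained a decomposition into compact pieces, without identifying them. The closest results concern the energy-critical wave equation. There, resolution holds for radial solutions \cite{DKM,JL} and, without symmetry, along a sequence of times \cite{DJKM}. The nonradial statement with fixed profiles holds below a threshold and fails above it, because of sign-changing solitons \cite{CHS1,CHS2}.

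Our proof has three steps.

\begin{enumerate}
\item \emph{Omega-limit solutions are radiationless.} This holds for every $f$ and follows from a maximum principle for the stress--energy tensor.
\item \emph{For generic $f$, radiationless solutions are nonnegative.} Near a negative minimum of $u$, some level surface touches a light ray. A rapidly oscillating perturbation of $f$ emits a wave along this ray. The wave may be reabsorbed after passing through a focus, but then its second harmonic escapes.
\item \emph{Nonnegative radiationless solutions are solitary waves.} Here positivity makes the Radon transform of $u$ completely monotone.
\end{enumerate}

\begin{remark}
We do not prove the conjecture for any explicitly given $f$. We do not treat complex fields or sign-changing solitary waves, and we do not claim that the remainder is asymptotic to a free wave.
\end{remark}

The first step occupies Section~\ref{s2}. The other two, and the main theorem, are in Section~\ref{s3}. Appendix~\ref{app} shows that generically there are no continuous families of profiles.

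\section{Almost convexity of the stress potential}\label{s2}

In this section we only assume that $f\in C^1(\R)$, $f(0)=0$, and
\begin{equation}\label{growth}
|f'(u)|\le C_0(|u|^\theta+u^2),\qquad 0<\theta<1 .
\end{equation}
Solutions have norm at most $N$, and constants depend only on $C_0$, $\theta$, $N$. The map $f:H^1\to L^2$ is Lipschitz on bounded sets. So \eqref{kg} is locally well-posed and stable under forcing which is small in $L^1_tL^2_x$. Small solutions stay small, by conservation of energy. Cutting off the data and using the finite speed of propagation, we get for small $\epsilon$
\begin{equation}\label{ext}
\int_{|x-x_0|>r}e_0(t')\le\epsilon\quad\Longrightarrow\quad\int_{|x-x_0|>r+1+|t-t'|}e_0(t)\le C\epsilon .
\end{equation}

Let $W(u)=u^2/2-\int_0^uf$, $\mathcal L=\frac12(u_t^2-|\nabla u|^2)-W(u)$, $e=u_t^2-\mathcal L$, and $u_1=\p_{x_1}u$. By the local conservation of energy, there is a Lipschitz function $A(y,t)$ such that
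\[
A_y=\int_{x_1<y}e\,dx,\qquad A_t=\int_{x_1<y}u_tu_1\,dx .
\]
This is the classical Airy stress function of the projected stress--energy tensor; for the link between such potentials and convexity, cf.\ \cite{Serre}. We write $A_i$ when $x_1$ is replaced by $x_i$. Conservation of momentum gives $A_{tt}=\int_{x_1=y}(u_1^2+\mathcal L)$. Hence, for $v\in[-1,1]$,
\begin{gather}
A_{tt}+A_{yy}=\int_{x_1=y}(u_t^2+u_1^2),\label{lap}\\
(\p_t+v\p_y)^2A=\int_{x_1=y}\big((u_1+vu_t)^2+(1-v^2)\mathcal L\big).\label{dir}
\end{gather}
Moreover, by \eqref{kg},
\begin{equation}\label{vir}
\mathcal L=\tfrac14\Box(u^2)+O(|u|^{2+\theta}+u^4).
\end{equation}
For $Y=(y,t)$, we denote
\[
D^v_\ell A(Y)=A(Y+\ell(v,1))+A(Y-\ell(v,1))-2A(Y).
\]

\begin{theorem}\label{convex}
Let $\gamma=\theta/100$. If $u$ is a solution on $[t-\ell,t+\ell]$, then $D^v_\ell A(y,t)\ge-C\ell^{1-\gamma}$ for all $y\in\R$ and $|v|\le1$.
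\end{theorem}

\begin{proof}
We may assume that $y=t=0$ and that $\ell$ is large. Put $R=\ell^{1-\gamma}$ and $h=R^{1/4}$. Let $A^h=A*(\rho_h\otimes\rho_h)$, where $\rho_h\ge0$ is a standard even mollifier supported in $[-h,h]$. Then $|A^h-A|\lesssim h$. Let $l(t)$ be the affine function with $l(\pm\ell)=A(\pm v\ell,\pm\ell)$, and let $C_1>\sup|A_y|$. The function
\[
\Phi=A^h-l(t)-C_1\sqrt{(y-vt)^2+R^2}+Rt^2/\ell^2,\qquad|t|\le\ell-h,
\]
attains its maximum at a point $(y_0,t_0)$. If $|t_0|\ge\ell-R$, then $\Phi(0,0)\le\Phi(y_0,t_0)\lesssim R$, which is the claim.

Suppose that $|t_0|<\ell-R$. Then
\begin{equation}\label{touch}
(\p_t+v\p_y)^2A^h(y_0,t_0)\le-2R/\ell^2,
\end{equation}
and within distance $50h$ of $(y_0,t_0)$ the function $A^h$ exceeds its tangent plane by at most $Ch^2/R$. By \eqref{lap}, $A^h$ is subharmonic, so the mean value formula yields
\begin{equation}\label{quiet}
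\int_{|t-t_0|<h}\int_{|x_1-y_0|<10h}(u_t^2+u_1^2)\,dx\,dt\lesssim h^2/R .
\end{equation}

Consider a cube $I$ with side in $[1,2]$ in the slab $|x_1-y_0|<10h$. Choose a time at which the inner integral in \eqref{quiet} is $O(h/R)$. At this time, $u$ has $L^2$ norm $O(h^{-1/2})$ on some $x_1$-translate of $I$ in the slab. Integrating first $u_1$ and then $u_t$, we get $\|u(t)\|_{L^2(I)}\lesssim h^{-1/2}$ for all $|t-t_0|<h$. Interpolation with $L^6$ gives $\|u(t)\|_{L^4(I)}\lesssim h^{-1/8}$. Summing over cubes, we find for every subslab $S$ of width at least one:
\begin{equation}\label{small}
\int_S(|u|^{2+\theta}+u^4)\lesssim h^{-\theta/8}\int_Se_0,\qquad \int_Se\ge\frac12\int_Se_0 .
\end{equation}

Now put
\begin{gather*}
\mu=h^{-1}\int\rho_h(t-t_0)\int_{|x_1-y_0|<2h}e_0\,dx\,dt,\\
H(r)=A^h(y_0+r,t_0)+A^h(y_0-r,t_0)-2A^h(y_0,t_0).
\end{gather*}
The derivative $H'(r)$ is an average of the energies of slabs of width $2r$. By \eqref{small}, $|H(1)|\lesssim\mu$, $H'\ge0$ on $[1,4h]$, and $H'\gtrsim h\mu$ on $[3h,4h]$. Since $H(4h)\lesssim h^2/R$, it follows that $\mu\lesssim1/R$.

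Finally, we insert \eqref{vir} in \eqref{dir}, mollify, and move one derivative from $\Box(u^2)$ to the mollifier. Using $|\rho_h'|\lesssim h^{-3/2}\rho_h^{1/2}$, \eqref{quiet}, and \eqref{small}, we obtain
\[
(\p_t+v\p_y)^2A^h(y_0,t_0)\ge-C\big(h^{-1}(\mu/R)^{1/2}+h^{-\theta/8}\mu\big)\ge-Ch^{-\theta/8}/R .
\]
With \eqref{touch}, this gives $\ell^{-2\gamma}\lesssim R^{-\theta/32}$, which is false for large $\ell$.
\end{proof}

Let $S^\pm_\ell(Y)=\big(A(Y\pm\ell(v,1))-A(Y)\big)/\ell$. Applying Theorem~\ref{convex} on dyadic scales, we get
\begin{equation}\label{slope}
S^\pm_\ell(Y)\le S^\pm_{2^k\ell}(Y)+C\ell^{-\gamma},\qquad k\ge0,
\end{equation}
as long as the solution is defined at the times involved.

\begin{lemma}\label{char}
(i) For a solution on $[0,\infty)$ and $v\in[-1,1]$, the limit of $A(vt,t)/t$ as $t\to\infty$ exists.

(ii) If $u$ is radiationless with velocity $v\in\R^3$, then $D^{v_i}_\ell A_i(0)\le C\ell^{1-\gamma}$ for $i=1,2,3$. Conversely, a solution on $\R$ with $D^{v_i}_\ell A_i(0)\le o(\ell)$ as $\ell\to\infty$, $i=1,2,3$, is radiationless with velocity $v$.
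\end{lemma}

\begin{proof}
(i) By \eqref{slope}, the functions $2^{-k}A(2^kvt,2^kt)$ converge locally uniformly on $t\ge0$. The limit $G$ is convex by Theorem~\ref{convex}, and $G(2t)=2G(t)$. So $G$ is linear.

(ii) Take $i=1$. By (i), the limits $\lambda_\pm=\lim_{\ell\to\infty}S^\pm_\ell(Y)$ exist, and they do not depend on $Y$. By \eqref{slope}, $S^\pm_\ell\le\lambda_\pm+C\ell^{-\gamma}$. If $u$ is radiationless, then $\nabla A\to0$ along $y=v_1t-\eta|t|$ for every $\eta>0$. Hence $\lambda_\pm=0$, and the first claim follows.

Conversely, let $\lambda_++\lambda_-\le0$. Then $|S^+_\ell-\lambda_+|\le C\ell^{-\gamma}$ everywhere. Since $A_y(y,0)$ has limits as $y\to\pm\infty$, the functions $A(\ell Y)/\ell$ converge to a function which is linear on each side of the line $y=v_1t$. Thus, for test functions $\phi$ supported off this line,
\[
\frac1\ell\iint\phi\Big(\frac{x_1}\ell,\frac t\ell\Big)(u_t^2+u_1^2)\,dx\,dt\to0,\qquad
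\frac1\ell\iint\phi\Big(\frac{x_1}\ell,\frac t\ell\Big)\,e\,dx\,dt\to0 .
\]
By the first relation and the inequality $\|z\|_{L^6}\lesssim\prod_i\|\p_iz\|_{L^2}^{1/3}$, applied to cutoffs of $u$, we may replace $e$ by $e_0$ in the second. The same holds for $i=2,3$, while the region $|x|>2|t|$ is controlled by \eqref{ext}. So, for each $\eta>0$, the mean of $\int_{|x-vt|>\eta|t|}e_0$ over $\ell<|t|<2\ell$ tends to zero. To remove the averaging, apply \eqref{ext} with a suitable $t'$ between $(1-\eta)t$ and $t$.
\end{proof}

\begin{lemma}\label{compact}
Let $f_n\to f$ in $C^1_{\rm loc}$, with \eqref{growth} holding uniformly. Let $u_n$ be corresponding solutions of norm at most $N$ on intervals exhausting $\R$. Assume that, for some $|v|\le1$,
\begin{equation}\label{hyp}
\limsup_{n\to\infty}D^{v_i}_\ell A_i[u_n](0)\le C\ell^{1-\gamma}\qquad\forall\ell>0,\quad i=1,2,3 .
\end{equation}
Then a subsequence converges in $C_{\rm loc}(\R,L^2_{\rm loc})$ to a radiationless solution with velocity $v$. This applies in particular to radiationless $u_n$ with velocities $v_n\to v$.
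\end{lemma}

\begin{proof}
A subsequence converges in this space, and weakly in $H^1\times L^2$ at each time, to a solution $u$. Let $r_n=u_n-u$. Since
\[
|f_n(u+r_n)-f_n(r_n)|\lesssim|u|(1+u^2+r_n^2)
\]
and $r_n^4\rightharpoonup0$ in $L^{3/2}$, we have $f_n(u_n)-f_n(r_n)-f(u)\to0$ in $L^1_{\rm loc}(\R,L^2)$. So, on bounded intervals, $r_n$ is $o(1)$-close in $H^1\times L^2$ to an exact solution $\tilde r_n$ of norm at most $3N$. By the weak convergence, $\nabla A_i[u_n]-\nabla A_i[u]-\nabla A_i[\tilde r_n]\to0$ pointwise and boundedly. Theorem~\ref{convex} for $\tilde r_n$ and \eqref{hyp} now give $D^{v_i}_\ell A_i[u](0)\lesssim\ell^{1-\gamma}$, and Lemma~\ref{char} applies.
\end{proof}

\begin{theorem}\label{omega}
Let $u$ be a solution of finite norm on $[0,\infty)$. Let $t_n\to\infty$ and $x_n/t_n\to v$, $|v|\le1$. Then a subsequence of $u(\cdot+x_n,\cdot+t_n)$ converges to a radiationless solution with velocity $v$.
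\end{theorem}

\begin{proof}
Fix $\ell$ and $i$. Use \eqref{slope} at $Y_n=(x_{n,i},t_n)$, with $\ell_n=2^k\ell\in[t_n/4,t_n/2]$. By Lemma~\ref{char}(i), $S^+_{\ell_n}(Y_n)+S^-_{\ell_n}(Y_n)\to0$. This proves \eqref{hyp}.
\end{proof}

If $\liminf|x_n|/t_n>1$, the translates tend to zero by \eqref{ext}.

\section{Radiationless solutions to nonlinear Klein--Gordon equation}\label{s3}

Fix $\theta\in(0,1)$, $C_*>0$, and $b\in(0,\infty]$.

\begin{assumption}\label{ass}
The function $f\in C^1(\R)\cap C^\infty(\R\setminus\{0\})$ satisfies $f^{(k)}(u)=o(|u|^{1+\theta-k})$ as $u\to0$ for all $k\ge0$, and
\begin{equation}\label{ineq}
|f'(u)|\le C_*(1+u^2)\quad\forall u\in\R,\qquad f(u)\ge u\quad\mbox{for }-b\le u<0 .
\end{equation}
\end{assumption}

We denote by $\mathcal F$ the set of such $f$, with the topology of the seminorms
\[
\sup_{0<|u|\le j}|u|^{k-1-\theta}|f^{(k)}(u)|,\qquad j\ge1,\quad k\ge0 .
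\]
It is a closed convex subset of a Fr\'echet space, hence a Baire space. A property holds for \emph{generic} $f$ if it holds on a dense $G_\delta$ subset of $\mathcal F$.

\begin{example}
For $b=\infty$ and $C_*$ large, $\mathcal F$ contains $|u|^p$, $\max(u,0)^p$, and $-|u|^{p-1}u$ with $1+\theta<p\le3$, as well as $u^2-\lambda u^3$ with $\lambda\ge0$. For $b=1$ it also contains $|u|^{p-1}u$. When $b=\infty$, the condition $u\ge-b$ used below is void.
\end{example}

We call $f$ \emph{simple} if $f\in C_c^\infty(\R\setminus\{0\})$ and both inequalities in \eqref{ineq} are strict. Simple functions are dense in $\mathcal F$: multiply $f$ by $1-\epsilon$, by a cutoff near zero, and by a logarithmically slow cutoff near infinity.

\subsection{Regularity}

\begin{lemma}\label{slow}
A nonzero radiationless solution has velocity $|v|<1$.
\end{lemma}

\begin{proof}
Suppose that $v=(1,0,0)$. By \eqref{dir}, $A$ is convex along the lines $y-t=\mathrm{const}$. By the proof of Lemma~\ref{char}, it grows sublinearly along them. So $u_t+u_1=0$, and almost every slice $\phi=u(x_1,\cdot,0)\in H^1(\R^2)$ solves $-\Delta\phi+\phi=f(\phi)$. Therefore,
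\[
\|\nabla\phi\|_{L^2}^2+\tfrac12\|\phi\|_{L^2}^2\lesssim\|\phi\|_{L^6}^6\lesssim\|\phi\|_{L^4}^4\|\nabla\phi\|_{L^2}^2 ,
\]
and $\|\phi\|_{L^4}$ is either zero or bounded below. By the trace theorem, it is continuous in $x_1$ and vanishes at infinity. Thus $u=0$.
\end{proof}

Let $G_+$ and $G_-$ be the retarded and advanced inverses of $\Box+1$, and let
\[
\Gamma_L=\{(x,t):\ |x|\le L+(1-1/L)|t|\},\qquad L\in\mathbb N .
\]

\begin{lemma}\label{green}
(i) Let $u=G_+F$ have norm at most $N$ on $(-\infty,T]$, where $|F|\le C_1|u|^3$ and $|\nabla F|\le C_1u^2|\nabla u|$. Then $u$ is bounded and H\"older continuous, with bounds depending only on $N$ and $C_1$.

(ii) Let $\supp F\subset\Gamma_L$ and $M_F=\sup_t\|F(t)\|_{L^1\cap L^2}<\infty$. For each ball $K\subset\R^4$ there is a ball $K'$ such that
\[
\|G_+F\|_{H^{k+1}(K)}\lesssim\|F\|_{H^k(K')}+M_F,\qquad k\ge0 .
\]
If a backward null half-line from $X$ misses $\Gamma_L$, then $G_+F$ is microlocally smooth at $X$ in the corresponding codirections, with bounds $O(M_F)$. The same holds for $G_-$ and forward half-lines.
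\end{lemma}

\begin{proof}
(i) The Littlewood--Paley piece of $u$ at frequency $\lambda\ge2$ is
\[
u_\lambda(t)=\lambda^{-1}\int_0^\infty E_\lambda(\tau)*\nabla F(t-\tau)\,d\tau .
\]
Here $E_\lambda$ is the kernel of $\lambda\nabla\Delta^{-1}\langle\nabla\rangle^{-1}\sin\tau\langle\nabla\rangle$ localized at this frequency, and $|E_\lambda|$ is radial. The dispersive estimate gives $\|E_\lambda(\tau)\|_{L^\infty}\lesssim\lambda^{3/2}\tau^{-3/2}$. The Plancherel theorem, the Hardy inequality, and nonstationary phase in $|x|<\tau/4$ give $\||x|^{-1}E_\lambda(\tau)\|_{L^2}\lesssim\lambda^{3/2}(1+\lambda\tau)^{-1}$. The integral of $u^4$ over any sphere is at most $4\|u\|_{L^6}^3\|\nabla u\|_{L^2}$, so
\[
\|E_\lambda*\nabla F\|_{L^\infty}\lesssim\min\big(\||x|^{-1}E_\lambda\|_{L^2},\ \|E_\lambda\|_{L^\infty}\big).
\]
Splitting the integral at $\tau=\lambda^2$, we get $\|u_\lambda\|_{L^\infty}\lesssim\lambda^{-1/2}\log\lambda$. H\"older continuity in time follows by interpolation with $u_t\in L^\infty_tL^2_x$.

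(ii) For compactly supported $F$, these are the energy estimate and the propagation of singularities. A point of $K$ and a point of $\Gamma_L$ in the remote past differ by a uniformly timelike vector. At such vectors the kernel of $G_+$ is a constant times $J_1(\sqrt{t^2-|x|^2})/\sqrt{t^2-|x|^2}$, and all its derivatives are $O(t^{-3/2})$. So the remote past contributes a smooth function, with bounds $O(M_F)$.
\end{proof}

\begin{theorem}\label{regular}
Let $f$ be simple and vanish on $[-a,a]$. Let $u$ be radiationless, of norm at most $N$, with velocity $|v|<1$. Then $u=G_\pm f(u)$, and $u$ has a H\"older bound depending only on $N$ and $\sup|f'(s)|/s^2$. For each $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{tube}
|u|\le a/2\qquad\mbox{for}\quad|x-vt|\ge C_\eta+\eta|t| .
\end{equation}
In particular, $|u|\le a/2$ outside some $\Gamma_L$. Moreover, $u$ is smooth, and $\|u\|_{H^{k+1}(K)}$, $k\ge1$, is bounded in terms of $k$, $K$, $L$, $N$, $a$, and $\|f\|_{C^k}$.
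\end{theorem}

\begin{proof}
Free waves with Fourier data in $C_c^\infty$ and group velocities different from $v$ are dense in the energy space. They are asymptotically orthogonal to $u$ as $t\to\pm\infty$. So the Duhamel formula gives $u=G_\pm f(u)$. Lemma~\ref{green}(i) gives the H\"older bound, which turns the decay of energy into \eqref{tube}. The last claim follows by iterating Lemma~\ref{green}(ii) and the Moser estimate for $f(u)$.
\end{proof}

\subsection{Positivity}

Let $\mathcal X_a$ be the Fr\'echet space of smooth functions supported in $a\le|u|\le1/a$.

\begin{theorem}\label{positive}
Let $f_0$ be simple, let $N>0$, and let $a>0$ be small enough. There are $f\in\mathcal X_a$ arbitrarily close to $f_0$ such that every radiationless solution $u\ge-b$ of norm at most $N$ satisfies $u\ge-a$.
\end{theorem}

We write $\zeta\cdot\zeta'$ for the Minkowski product of covectors, with $\zeta^2=\zeta_t^2-|\zeta_x|^2$. A point is \emph{characteristic} if $du\ne0$ and $(du)^2=0$. Its \emph{ray} is the null line through it in the direction dual to $du$. Null lines are parametrized by $t$, and a dot denotes the derivative along them. At a characteristic point where $du=\zeta$, one has along the ray
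\begin{equation}\label{fold}
\dot u=0,\qquad\tfrac{d}{dt}(du)^2=2\tfrac{d}{dt}(\zeta\cdot du)=2\zeta_t\ddot u .
\end{equation}
So, where $\ddot u\ne0$, the characteristic points form a hypersurface transversal to the rays.

The proof uses the semiclassical wave front set $\WF$ and its propagation \cite[Appendix E]{DZ}, and the WKB--Maslov construction \cite{Dui}. The use of nonlinear interactions to produce detectable waves is familiar from inverse problems \cite{KLU}.

\begin{proof}
Let $\mathcal O$ be a neighborhood of $f_0$ in $\mathcal X_a$ consisting of simple functions with $|f'(s)|\le C_1s^2$, where $C_1$ does not depend on $a$. Call a solution \emph{admissible} if it is radiationless, has norm at most $N$, and satisfies $u\ge-b$. By Theorem~\ref{regular}, admissible solutions satisfy $|u|<1/a$ if $a$ is small. Call $f\in\mathcal O$ \emph{bad} if some admissible solution takes a value below $-a$. We will show that the bad set is meager.

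\medskip\noindent\emph{Step 1. A characteristic point.}
Let $f$ be bad. The admissible solutions form a translation invariant set, which is compact in $C_{\rm loc}(\R^4)$ by Lemma~\ref{compact} and Theorem~\ref{regular}. So one of them attains its global minimum $s_0<-a$ at the origin. At any minimum point the Hessian of $u$ is nonnegative, and
\[
u_{tt}-\Delta u=f(s_0)-s_0>0 .
\]
Hence the second derivative of $u$ in any direction $(\omega,1)$, $|\omega|\le1$, is at least $(\sqrt{u_{tt}}-\sqrt{\Delta u})^2>0$.

Take $L$ from Theorem~\ref{regular}. The set $K_0=\Gamma_L\cap\{|t|\le|x|+1\}$ is compact. Let $K$ be a closed ball whose interior contains the intersections of $\Gamma_L$ with all null lines passing within distance one of $K_0$. Choose a small $\epsilon<1$ and then a regular value $s\in(s_0,-a)$ of $u$ so close to $s_0$ that:
\begin{itemize}
\item $\ddot u>0$ in all null directions on $K\cap\{u\le s\}$;
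\item $u>s$ on the disc $\{t=\epsilon,\ |x|\le\epsilon\}$.
\end{itemize}
There is a point $X'=(0,t')$, $0<t'<\epsilon$, with $u(X')=s$.

We claim that $K_0\cap\{u=s\}$ contains a characteristic point. Otherwise $(du)^2$ keeps its sign along any curve in this set. If $(du)^2<0$ at $X'$, the solution to $dx/dt=-u_t\nabla u/|\nabla u|^2$ stays in the level set and has speed less than one. It thus reaches the disc, which is impossible. If $(du)^2>0$ at $X'$, the equation $u(x_1,0,0,t)=s$ defines a curve with $|dt/dx_1|<1$ for all $x_1\ge0$. This unbounded curve stays in $K_0$, which is also impossible.

\medskip\noindent\emph{Step 2. The choice of a ray.}
Let $\mathcal C$ be a small piece of the characteristic hypersurface through the point just found. The ray of this point meets $\{u=s\}$ in finitely many points, and each intersection is either transversal or a nondegenerate tangency. For $X\in\mathcal C$, the tangencies continue to smooth families $Y_i(X)$ of critical points of $u$ on the ray of $X$. The sets
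\[
\mathcal Z_i=\{X\in\mathcal C:\ u(Y_i(X))=u(X),\ \ du(Y_i(X))\parallel du(X)\}
\]
are closed. We pick $X\in\mathcal C$ off their boundaries, and rename $u(X)$ as $s$.

Suppose that $X$ is interior to $\mathcal Z_i$, and write $du(Y_i)=c\,du(X)$. The vector $Y_i-X$ is a multiple of the null vector dual to $du(X)$. Hence $du(X)$ annihilates the derivatives of $Y_i-X$ along $\mathcal C$. Differentiating $u(Y_i)=u(X)$, we get $(c-1)\,du|_{T\mathcal C}=0$. Now $du|_{T\mathcal C}\ne0$, because $du$ annihilates the ray, which is transversal to $\mathcal C$. So $c=1$. Also, $Y_i$ is a local diffeomorphism of characteristic hypersurfaces, since the same construction provides its inverse.

We thus obtain a ray $\mathcal R$ with the following properties, for suitable $\chi\in C_c^\infty((-1/a,-a))$, numbers $\nu_1=1<\nu_2$, $\nu_0=\nu_1+\nu_2$, and balls $B_j\subset K$ with rational centers and radii.
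\begin{enumerate}
\item[(P1)] $\mathcal R$ is the ray of characteristic points $X_j\in B_j$, $1\le j\le m$, ordered by time, at which $u$ has the same value $s$ and the same differential $\zeta$. One has $\chi(s)>0$, and $\ddot u>0$ in all null directions on each $\bar B_j$.
\item[(P2)] At all other points of $\mathcal R$ where $u\in\supp\chi$, the covector $du$ is not a multiple of $\zeta$, and $(\nu_0\zeta\pm\nu_i\,du)^2\ne0$ for $i=1,2$.
\item[(P3)] The ray of every characteristic point $X\in B_1$ contains a point of each $\bar B_j$ at which $u$ and $du$ are the same as at $X$.
\end{enumerate}
Only (P2) needs an explanation. At the finitely many other points of $\mathcal R\cap\{u=s\}$, the covector $du$ is not a multiple of $\zeta$, so $(du)^2$ and $\zeta\cdot du$ are not both zero. Thus (P2) holds there for all but finitely many $\nu_2$. At $X_j$, the functions $(du)^2$ and $(\nu_0\zeta\pm\nu_i\,du)^2$ have simple zeros on $\mathcal R$, by \eqref{fold}. So it suffices to take $\supp\chi$ close to $s$.

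Since these zeros are simple, there is a closed neighborhood $\mathcal V$ of $u$ in $C^3(K)$ with the following property. Any smooth $\tilde u\in\mathcal V$ which satisfies (P3), and $|\tilde u|\le a/2$ outside $\Gamma_L$, also satisfies (P1) and (P2) on a nearby ray, with the same $\chi$ and $\nu_i$. Let $\mathcal E$ be the set of $f\in\mathcal O$ having an admissible solution $\tilde u$ of this kind. It is closed in $\mathcal O$ by Lemma~\ref{compact} and Theorem~\ref{regular}; condition (P3) passes to the limit because characteristic points in $B_1$ persist under perturbations. There are countably many choices of $L$ and $B_j$, and $C^3(K)$ is separable. So countably many sets $\mathcal E$ cover the bad set. It remains to show that $\mathcal E$ has no interior points.

\medskip\noindent\emph{Step 3. The perturbation.}
Suppose that $f$ is interior to $\mathcal E$. Put
\[
g(u)=\chi(u)(\cos\Lambda\nu_1u+\cos\Lambda\nu_2u),\qquad\delta=\Lambda^{-M},\qquad\Lambda\to\infty .
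\]
If $M$ is fixed and large enough, then $f+\delta g\in\mathcal E$. Let $u=u_\Lambda$ be a corresponding solution. Below, the exponents $C$ do not depend on $M$, and \emph{negligible} means $O(\Lambda^{-\infty})$.

Let $T=\log\log\Lambda$. Let $u_0$ coincide with $u$ for $t\le-T$ and solve the unperturbed equation for $t\ge-T$. Let $w$ vanish for $t\le-T$ and solve
\[
Pw=g(u_0),\qquad P=\Box+1-f'(u_0),\qquad t\ge-T .
\]
The Gronwall inequality and the embedding $H^1\subset L^4$ give, in $H^1\times L^2$ for $t\le T$,
\[
w=O(\Lambda^C),\qquad u-u_0=O(\delta\Lambda^C),\qquad u-u_0-\delta w=O(\delta^2\Lambda^C).
\]
Lemma~\ref{green}(i) applies to $u_0$, so $u-u_0\to0$ uniformly for $t\le T$. Thus the source $(\Box+1)u_0$ is supported in $\Gamma_L$ for $t\le T$. It equals $f(u_0)$ on any fixed ball once $\Lambda$ is large. Iterating Lemma~\ref{green}(ii), we see that every derivative of $u_0$ is locally bounded as $\Lambda\to\infty$.

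For large $M$, the functions $u$ are bounded in $C^{10}(K)$, and interpolation gives
\begin{equation}\label{close}
\|u-u_0\|_{C^3(K)}=O(\Lambda^{-2}).
\end{equation}
Along a subsequence, $u_0\to u_\infty$ in $C^\infty_{\rm loc}$, and $u_\infty$ satisfies (P1)--(P3). From now on $\mathcal R$, $X_j$, $\zeta$ refer to $u_\infty$. The semiclassical estimates below are uniform, since the phases and the coefficients of $P$ converge in $C^\infty_{\rm loc}$. By Taylor's formula, in $L^1_{\rm loc}$,
\begin{equation}\label{taylor}
Pu=S_0+\delta g(u_0)+\delta^2S_2+O(\delta^3\Lambda^C),\qquad S_2=g'(u_0)w+\tfrac12f''(u_0)w^2,
\end{equation}
where $S_0=f(u_0)-f'(u_0)u_0$ is bounded in $C^\infty_{\rm loc}$.

\medskip\noindent\emph{Step 4. The first harmonic.}
Let $\mathcal C_j$ be the characteristic hypersurface of $u_0$ near $X_j$. Let $\varphi_j$ equal $u_0$ on $\mathcal C_j$ and be constant along the rays. Then $(d\varphi_j)^2=0$, and near $X_j$
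\[
u_0=\varphi_j+\sigma_j^2,\qquad \mathcal C_j=\{\sigma_j=0\},
\]
with $\sigma_j$ smooth and $q_j:=\dot\sigma_j|_{\mathcal C_j}>0$.

Continue $\varphi=\varphi_1$ along the rays. By (P3), it is smooth near each $X_j$, and the phases constructed from $u$ in place of $u_0$ coincide exactly. So $\varphi-\varphi_j=O(\Lambda^{-2})$ by \eqref{close}. By interpolation, $\Lambda(\varphi-\varphi_j)\to0$ in $C^\infty$, and we absorb this difference into the amplitudes.

Label the rays by $z\in\mathcal C_1$. For a suitable measure $dz$, one has $dx\,dt=|J|\,dt\,dz$, where $J=(1+\kappa_1\tau)(1+\kappa_2\tau)$. Here $\kappa_1,\kappa_2$ are the principal curvatures of the wave front at $z$, and $\tau$ is the time elapsed since $z$. Away from the zeros of $J$, the leading amplitude of a wave with phase $\lambda\varphi$, $\lambda>0$, is proportional to $J^{-1/2}$ on each ray. The Maslov rule fixes the square root:
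\begin{equation}\label{maslov}
J^{1/2}|_{\mathcal C_j}=|J|^{1/2}(\pm i)^{k_j},\qquad0=k_1\le k_2\le\dots\le k_m\le2 .
\end{equation}
Here $k_j$ counts the zeros of $J$ passed, with multiplicity, and the sign does not depend on $j$ or $\lambda$. Define
\[
Z_0=0,\qquad Z_j(z)=\sum_{l\le j}q_l^{-1}J^{1/2}|_{\mathcal C_l}.
\]
In the leading terms below, these quantities can be computed for $u_\infty$.

Let $\nu>0$, and let $p(z)\ge0$ be smooth and supported close to $X_1$. The WKB--Maslov construction gives a beam $\psi$, bounded in $L^2_{\rm loc}$ and $O(\Lambda^C)$ pointwise, such that $P\psi$ is negligible. Away from the focal points, $\psi=(pJ^{-1/2}+O(\Lambda^{-1}))e^{i\Lambda\nu\varphi}$.

Let $\vartheta(t)\in C_c^\infty(\R)$ equal one on a long interval, outside which the beam stays away from $\Gamma_L$. Recall that $u=G_+F=G_-F$, with $F=(f+\delta g)(u)$ supported in $\Gamma_L$. By Lemma~\ref{green}(ii), $u$ is microlocally smooth at both ends of the beam, uniformly in $\Lambda$. Integration by parts shows that
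\begin{equation}\label{norad}
\iint\vartheta\,\bar\psi\,Pu\,dx\,dt=O(\Lambda^{-\infty}).
\end{equation}

Take $\nu=\nu_1$. By \eqref{taylor} and \eqref{norad}, $\iint\vartheta\bar\psi g(u_0)=O(\delta\Lambda^C)$. By (P2), only the term $\frac12\chi(u_0)e^{i\Lambda\nu_1u_0}$ near the points $X_j$ contributes to this integral. Stationary phase along the rays gives
\[
\iint\vartheta\bar\psi g(u_0)=\tfrac12\sqrt\pi\,e^{i\pi/4}\Lambda^{-1/2}\Big(\int p\,\chi\,Z_m\,dz+o(1)\Big),
\]
where $\chi$ stands for $\chi(u_\infty(z))$. Hence $Z_m=0$ for $z$ near $X_1$.

Taking the imaginary part and using \eqref{maslov}, we see that no $k_j$ equals one. So $Z_m$ is a sum of positive terms followed by negative terms. Since it vanishes,
\begin{equation}\label{signs}
m\ge2,\qquad Z_j>0\quad\mbox{for }1\le j<m .
\end{equation}

\medskip\noindent\emph{Step 5. The trapped wave.}
We now construct the forward solution $w_\lambda$ to $Pw_\lambda=\chi(u_0)e^{i\lambda u_0}$, with the right-hand side cut off to small neighborhoods of the $X_j$. This is the simplest case of the parametrix of \cite{MU}. Let $\Psi(r)=\int_{-\infty}^re^{is^2}ds$. Near $X_j$, we apply $P$ to
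\[
\lambda^{-3/2}\alpha\,e^{i\lambda\varphi_j}\Psi(\sqrt\lambda\,\sigma_j)+\lambda^{-2}\beta\,e^{i\lambda u_0}.
\]
The terms containing $\Psi$ vanish if $\alpha$ solves the transport equations. What remains is
\[
e^{i\lambda u_0}\big(2i\alpha(d\varphi_j\cdot d\sigma_j+\sigma_j(d\sigma_j)^2)-(du_0)^2\beta+O(\lambda^{-1})\big).
\]
We take $\alpha=\chi/(2iq_j\p_t\varphi_j)$ on $\mathcal C_j$. Then we find $\beta$ by dividing by $(du_0)^2$, which has a simple zero on $\mathcal C_j$. The same procedure solves for all lower order terms. The outgoing waves are continued along the rays, as $\psi$ was. Near $X_j$, the result is
\begin{equation}\label{fresnel}
w_\lambda=c(z)\lambda^{-3/2}\chi J^{-1/2}e^{i\lambda\varphi}\Big(Z_{j-1}+(Z_j-Z_{j-1})\frac{\Psi(\sqrt\lambda\sigma_j)}{\Psi(\infty)}\Big)+\lambda^{-2}\beta e^{i\lambda u_0},
\end{equation}
up to terms of the same form with amplitudes $o(1)$ in $C^\infty$. The factor $c(z)=\Psi(\infty)/(2i\p_t\varphi)$ does not depend on $j$.

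Put $w^\sharp=\operatorname{Re}(w_{\Lambda\nu_1}+w_{\Lambda\nu_2})$ and $w^\flat=w-w^\sharp$. On bounded time intervals,
\begin{equation}\label{l4}
\|w^\sharp(t)\|_{L^4}\lesssim\|w^\sharp(t)\|_{H^{3/4}}\lesssim\Lambda^{-3/4}.
\end{equation}
For $t\le T$, the function $w$ is $G_+$ of a source supported in $\Gamma_L$. So Lemma~\ref{green}(ii), ellipticity, and propagation of singularities give two facts.
\begin{itemize}
\item The sets $\WF(w^\sharp)$ and $\WF(w^\flat)$ are locally bounded. They consist of zero covectors, null covectors, and covectors $\pm\nu_i\,du_\infty$ at points where $u_\infty\in\supp\chi$.
\item Over $\mathcal R$, the set $\WF(w^\flat)$ contains no nonzero multiple of $\zeta$, by (P2). The only such multiples in $\WF(w^\sharp)$ are $\pm\nu_1\zeta$ and $\pm\nu_2\zeta$.
\end{itemize}

\medskip\noindent\emph{Step 6. The second harmonic.}
Take $\nu=\nu_0$ in \eqref{norad}. Now $S_0$ and $g(u_0)$ contribute negligibly, so for large $M$
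\begin{equation}\label{upper}
\iint\vartheta\bar\psi S_2=O(\delta\Lambda^C)=O(\Lambda^{-2}).
\end{equation}

We compute the left-hand side. Suppose that two covectors, taken from the wave front sets of $g'(u_0)$, $w^\sharp$, or $w^\flat$ at a point of $\mathcal R$, add up to $\nu_0\zeta$. If one of them is $\pm\nu_i\,du_\infty$ at a point other than the $X_j$, then by (P2) the other is neither null nor zero. It is then also a multiple of $du_\infty$, which contradicts (P2). So both covectors are null or zero. Their sum is null, so both are multiples of $\zeta$. Hence they are $\nu_1\zeta$ and $\nu_2\zeta$.

Therefore, if $\supp p$ is small, all terms containing $w^\flat$ are negligible, and $g'(u_0)w^\sharp$ contributes only near the $X_j$. By \eqref{l4}, the term $f''(u_0)(w^\sharp)^2$ contributes $O(\Lambda^{-3/2})$. To the leading order, we are left with the integrals
\[
\frac{i\Lambda\nu_k}4\iint\bar\psi\,\chi(u_0)e^{i\Lambda\nu_ku_0}\,w_{\Lambda\nu_l},\qquad\{k,l\}=\{1,2\},
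\]
cut off near the $X_j$.

We insert \eqref{fresnel}. The phase $\varphi$ cancels, leaving the factor $e^{i\Lambda\nu_k\sigma_j^2}$. The term with $\beta$ gives $O(\Lambda^{-3/2})$. The function $\Psi/\Psi(\infty)-1/2$ is odd, so it only meets the part of the amplitude which is odd in $\sigma_j$. One integration by parts in $\sigma_j$ shows that it also gives $O(\Lambda^{-3/2})$. For the rest, stationary phase yields
\[
\iint\vartheta\bar\psi S_2=\frac{c_1}{\Lambda}\int p\,c\,\chi^2\sum_{j=1}^m\frac{Z_{j-1}+Z_j}{q_j}\,dz+o(\Lambda^{-1}),
\]
where $c_1=\frac i8\Psi(\infty)\big(\nu_1^{1/2}\nu_2^{-3/2}+\nu_2^{1/2}\nu_1^{-3/2}\big)\ne0$. The Maslov factors have disappeared from the weights, since $\overline{J^{-1/2}}\,J^{-1/2}|J|=1$. The function $c(z)$ has constant argument, and the sum is positive by \eqref{signs}. This contradicts \eqref{upper}.
\end{proof}

\subsection{Reduction to solitary waves}

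The next result needs no genericity.

\begin{theorem}\label{liouville}
Let $f$ be simple. A nonnegative radiationless solution with velocity $v$ satisfies $u(x,t)=u(x-vt,0)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{slow}, we may assume that $|v|<1$, and we apply the Lorentz transformation which takes $v$ to zero. By Theorem~\ref{regular}, the transformed solution is smooth, bounded, and uniformly H\"older continuous. For each $\eta>0$, the function $F=f(u)$ is supported in a set $|x|\le C_\eta+\eta|t|$. We need to show that $u$ does not depend on $t$.

Let $\psi(X)=e^{-\kappa\langle X-X_0\rangle}$, with $\kappa>0$ so small that $|\Box\psi|\le\psi/2$. Since $u\ge0$, we have $\frac12\iint u\psi\le\iint F\psi$. Together with the H\"older bound, this gives
\begin{equation}\label{decay}
u(X_0)\lesssim e^{-\kappa'\operatorname{dist}(X_0,\supp F)},\qquad\kappa'>0 .
\end{equation}

Fix a unit vector $\omega$, and let $U(y,t)=\int_{x\cdot\omega=y}u$. By \eqref{decay}, $U$ is continuous and $0\le U\lesssim1+t^2$. Put $\xi_\pm=(y\pm t)/2$. In the region $\Omega_\eta=\{y>C_\eta+\eta|t|\}$, $\eta\le1/2$, we have $\p_{\xi_+}\p_{\xi_-}U=U$. With each of its points, $\Omega_\eta$ contains the quadrant $\xi_\pm'\ge\xi_\pm$, in which $U$ decays exponentially. So $U$ equals its own integral over this quadrant. Iterating, we get for every $k\ge0$
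\[
U(\xi_+,\xi_-)=\int_{\xi_+}^\infty\!\int_{\xi_-}^\infty\frac{(\xi_+'-\xi_+)^k(\xi_-'-\xi_-)^k}{k!^2}\,U(\xi_+',\xi_-')\,d\xi_-'\,d\xi_+' .
\]
Thus $U$ is completely monotone. By the Bernstein theorem in two variables \cite[Chapter 4]{Bochner},
\[
U=\int e^{-\alpha\xi_+-\beta\xi_-}\,d\mu(\alpha,\beta)
\]
with a positive measure $\mu$ on $[0,\infty)^2$. By uniqueness, $\mu$ is the same for all quadrants and all $\eta$. The equation forces $\alpha\beta=1$ on $\supp\mu$. The polynomial bound in $\Omega_\eta$ forces $|\alpha-\beta|\le\eta(\alpha+\beta)$. Since $\eta$ is arbitrary, $U=c(\omega)e^{-y}$ in $\Omega_{1/2}$.

Fix $\tau$, and let $z(x,t)=u(x,t+\tau)-u(x,t)$. The function $z(\cdot,t)$ decays exponentially, and its Radon transform vanishes for $|y|>C+|t|/2$. By the Helgason support theorem \cite{Helgason}, $z$ is supported in $|x|\le C+|t|/2$. It solves $\Box z+Vz=0$ with a smooth bounded $V$.

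Suppose that $z\ne0$. For a suitable $x_0$, the function $|x-x_0|^2-t^2/2$ attains a positive maximum on $\supp z$. Its positive level surfaces are strongly pseudoconvex for $\Box$. This contradicts H\"ormander's unique continuation theorem \cite[Theorem 28.3.4]{Hor}.
\end{proof}

\begin{theorem}\label{rigid}
For generic $f\in\mathcal F$, every nonzero radiationless solution $u\ge-b$ with velocity $v$ is a solitary wave $Q^v(x-x_0-vt)$.
\end{theorem}

\begin{proof}
Let $\mathcal B_N$ be the set of $f\in\mathcal F$ having a radiationless solution $u\ge-b$, of norm at most $N$ and with some velocity $v$, such that
\begin{equation}\label{move}
\max_{|\tau|\le N}\|u(\cdot+v\tau,\tau)-u(\cdot,0)\|_{L^2(|x|<1)}\ge1/N .
\end{equation}
By Lemma~\ref{compact}, $\mathcal B_N$ is closed. Suppose that it has an interior point $f_0$, which we can take simple. By Theorem~\ref{positive}, there are $a_n\to0$ and $f_n\in\mathcal B_N$, $f_n\to f_0$, whose solutions in \eqref{move} satisfy $u_n\ge-a_n$. A subsequence converges to a nonnegative radiationless solution for $f_0$ which satisfies \eqref{move}. This contradicts Theorem~\ref{liouville}. So each $\mathcal B_N$ is nowhere dense.

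Let $f\notin\bigcup_N\mathcal B_N$. By translation invariance, each radiationless $u\ge-b$ is a function of $x-vt$. By Lemma~\ref{slow}, if $u\ne0$, it is a Lorentz transform of a stationary solution $Q\in H^1$, $Q\ge-b$. Testing the equation with $\min(Q,0)$ and using \eqref{ineq}, we get $Q\ge0$, and then $Q>0$ by the maximum principle. By \cite{GNN,LN}, $Q$ is radial about some point and strictly decreasing.
\end{proof}

\subsection{Soliton resolution}

We are ready for the main result.

\begin{theorem}\label{main}
For generic $f\in\mathcal F$, the following holds. Let $u$ be a solution to \eqref{kg} such that
\[
\sup_{t\ge0}\|(u,u_t)\|_{H^1\times L^2}<\infty .
\]
If $b<\infty$, assume also that $u\ge-b$ for large $t$. Then there are an integer $n\ge0$, profiles $Q_j$, velocities $|v_j|<1$, and positions $x_j(t)$, $1\le j\le n$, such that
\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^nQ_j^{v_j}(\cdot-x_j(t))\Big\|_{L^q(\R^3)}=0\qquad\forall q\in(2,6).
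\]
Moreover, $x_j(t)/t\to v_j$, and $|x_j(t)-x_k(t)|\to\infty$ for $j\ne k$.
\end{theorem}

\begin{proof}
Take $f$ as in Theorem~\ref{rigid} and Lemma~\ref{heights}, and let $N$ be the norm of $u$. By interpolation, it is enough to treat $q=3$.

A profile satisfies $\|\nabla Q\|_{L^2}^2\lesssim\|Q\|_{L^6}^6$, so $\|\nabla Q\|_{L^2}\ge c>0$. Hence the solitary waves of norm at most $N$ have speeds bounded away from one. Their profiles are radial and bounded in $H^1$. By elliptic regularity, these profiles lie in a compact subset of $L^3\cap C_{\rm loc}$ which does not contain zero.

Let $t_k\to\infty$. By Theorems~\ref{omega} and~\ref{rigid}, each nonzero weak limit of $u(\cdot+y_k,t_k)$ is a translate of some $Q^v$, with $v=\lim y_k/t_k$ along a subsequence. The profile decomposition in $H^1$ \cite{HK} therefore has finitely many terms, and its remainder tends to zero in $L^3$. Since the sequence $t_k$ is arbitrary,
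\[
u(t)=\sum_{j=1}^{n(t)}Q_{j,t}^{v_j(t)}(\cdot-x_j(t))+o_{L^3}(1),\qquad v_j(t)-x_j(t)/t\to0,
\]
where the distances between the $x_j(t)$ tend to infinity.

By compactness, two well separated sums of this kind which are close in $L^3$ have the same number of terms, with close centers and close heights $Q(0)$. The map $t\mapsto u(t)\in L^3$ is uniformly continuous. So $n(t)$ is eventually constant, and the terms can be labeled so that the jumps of $x_j(t)$ and $Q_{j,t}(0)$ are $o(1)$. The limit points of $Q_{j,t}(0)$ thus form an interval. By Lemma~\ref{heights}, it is a single point. A profile is determined by its height, so $Q_{j,t}\to Q_j$.

It remains to show that $x_j(t)/t$ converges. Theorems~\ref{omega} and~\ref{rigid} give
\[
x_j(t+\tau)-x_j(t)=\tau x_j(t)/t+o(1),\qquad0\le\tau\le1 .
\]
So the limit points of $x_j(t)/t$ form a connected set. If $x_j(t_k)/t_k\to v$, then also $x_j(\tau t_k)/t_k\to\tau v$ uniformly for $1\le\tau\le2$. By Lemma~\ref{char}(i), $A_i(\ell Y)/\ell$ has a limit in the sector $|y|<t$ as $\ell\to\infty$. By \eqref{lap}, the Laplacian of this limit is a locally finite positive measure, which charges the segment $\{\tau(v_i,1):1\le\tau\le2\}$. This can happen for only countably many $v_i$. So the limit point is unique.
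\end{proof}

\appendix
\section{Absence of continuous families of profiles}\label{app}

\begin{lemma}\label{heights}
For generic $f\in\mathcal F$, the set of heights $Q(0)$ of profiles contains no nontrivial interval.
\end{lemma}

\begin{proof}
Fix $N$ and an open interval $I\subset(0,\infty)$ with rational endpoints. Consider the set of $f$ for which each $s\in I$ is the height of a profile with $\|Q\|_{H^1}\le N$. It is closed, by continuous dependence for the radial equation. Suppose that it has an interior point $f$, which we can take simple, with $f=0$ on $[-a,a]$.

Fix $s_0\in I$, and let $Q$ be the profile of height $s_0$. Choose $R$ with $Q(R)<a$. Let $\chi\ge0$ be smooth and supported near $s_0$, with $\chi(s_0)>0$. Let $Q_{s,\delta}$ be the regular radial solution of height $s$ for the nonlinearity $f+\delta\chi$. For $(s,\delta)$ near $(s_0,0)$ and $r$ near $R$,
\[
rQ_{s,\delta}(r)=c_-(s,\delta)e^{-r}+c_+(s,\delta)e^r .
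\]
All these solutions are profiles, so they decrease to zero, and $c_+\equiv0$. Hence $Z=\p_sQ_{s,\delta}$ and $\p_\delta Q_{s,\delta}$, taken at $(s_0,0)$, have zero Wronskian at $R$. By Green's formula,
\[
\int_0^R\chi(Q)Z\,r^2\,dr=0 .
\]
But $Q$ is strictly decreasing and $Z(0)=1$. So this integral is positive if $\supp\chi$ is small, which is a contradiction.
\end{proof}

\end{document}
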